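\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{hypothesis}{Hypothesis (H)}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\ }
\DeclareMathOperator{\divergence}{div}
\DeclareMathOperator*{\osc}{osc}

\title{Harnack inequalities for rough H\"ormander operators with drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a scale invariant Harnack inequality and H\"older continuity for divergence form equations with measurable coefficients built on arbitrary H\"ormander vector fields with drift. No group structure, time variable or estimate for a smooth model equation is assumed. We determine exactly between which points the weak Harnack inequality holds. For uniformly elliptic coefficients its range of exponents and its dependence on the ellipticity are optimal. The Harnack inequality also covers degenerate and unbounded diffusion matrices. The proof transports smooth densities along the flows of the vector fields.
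\end{abstract}

\section{Introduction}

\subsection{Motivation}

The Kolmogorov equation
\begin{equation}\label{eq:kolmogorov}
\partial_t u+v\cdot\nabla_x u=\nabla_v\cdot(a\nabla_v u)
\end{equation}
diffuses in the velocity only. For smooth $a$ its solutions are still smooth, by H\"ormander's theorem \cite{Hormander}. For $a$ merely measurable and uniformly elliptic they are H\"older continuous and satisfy a Harnack inequality \cite{WZ,GIMV}, as in the theory of De Giorgi \cite{DeGiorgi} and Nash \cite{Nash}. The natural common setting for these results is
\begin{equation}\label{eq:model}
X_0u+\sum_{i,j=1}^m X_i^*(a^{ij}X_ju)=0,
\end{equation}
where $a$ is rough and the smooth vector fields $X_0,\dots,X_m$ satisfy H\"ormander's condition.

Dietert and Hirsch \cite{DH} studied \eqref{eq:model} for $X_0=\partial_t+\tilde X_0$. They proved a supremum bound and a weak Harnack inequality, in the form of a spreading of positivity between fixed cylinders. Their results rest on three hypotheses: a gain of integrability for the equation with $a=\mathrm{id}$, the existence of suitable cutoffs on arbitrarily large domains, and a lower bound for a smooth dual problem. H\"older continuity for general vector fields was left to future work.

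We show that H\"ormander's condition alone gives the whole local theory, uniformly over all small scales.

\subsection{General setting and main results}

Let $X_0,\dots,X_m$ be smooth real vector fields on an open set $\Omega\subset\R^N$. Give $X_0$ the weight $2$, the other fields the weight $1$, and an iterated commutator the sum of the weights of its entries.

\begin{hypothesis}
There is a number $Q>2$ such that at each point of $\Omega$ some $N$ iterated commutators, whose weights add up to at most $Q$, form a basis of $\R^N$.
\end{hypothesis}

On a relatively compact subset, H\"ormander's condition implies (H) for some $Q$. One can take $Q=n+2$ for the heat equation in $\R^{1+n}$ and $Q=4n+2$ for \eqref{eq:kolmogorov} in $\R^{1+2n}$. We assume (H) throughout.

Let $Y_0,\dots,Y_J$ be the commutators of weight $\nu_j\le Q$, with $Y_i=X_i$ for $i\le m$. The distance $d_X(x,y)$ is the infimum of all $r$ for which an absolutely continuous curve $z:[0,1]\to\Omega$ with $\dot z=\sum_jh_jY_j(z)$ and $|h_j|\le r^{\nu_j}$ joins $x$ to $y$. Locally $c|x-y|\le d_X(x,y)\le C|x-y|^{1/Q}$. We write $B(x,r)$ for the balls of $d_X$ and $\BB(x,r)$ for Euclidean balls.

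The drift can be followed in one direction only, which the following notion records.

\begin{definition}[Reachable sets]
A curve $z:[0,1]\to\Omega$ is \emph{admissible} if $\dot z=\sum_{i=0}^mh_iX_i(z)$ with bounded measurable $h_i$ and $h_0\ge0$. We denote by $\cR_r(x)$ the set of endpoints of admissible curves from $x$ with $h_0\le r^2$ and $|h_1|,\dots,|h_m|\le r$. For an open set $D$, we denote by $\cR^D(x)$ the set of endpoints of all admissible curves from $x$ in $D$. For $x,y\in D$ we write $x\prec_Dy$ if $y$ is an interior point of the closure of $\cR^D(x)$.
\end{definition}

Put $Xu=(X_1u,\dots,X_mu)$ and $X^*A=\sum_{i\geq1}X_i^*A^i$, where $X_i^*=-X_i-\divergence X_i$. As in \cite{DH}, we consider
\begin{equation}\label{eq:P}
Pu=X_0u+X^*A-S,\qquad A=aXu+bu-f,\qquad S=c\cdot Xu+du-g,
\end{equation}
with measurable coefficients. The matrix $a$ need not be symmetric. We assume that there are measurable \emph{functions} $0<\lambda,\Lambda<\infty$ with
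\[
\lambda|\xi|^2\le|\xi|_a^2:=a\xi\cdot\xi,\qquad |a\xi|^2\le\Lambda|\xi|_a^2\qquad(\xi\in\R^m).
\]
If $|\cdot|_*$ is the norm dual to $|\cdot|_a$, then $|\xi|_a^2\le\Lambda|\xi|^2$ and $|\xi|^2\le\Lambda|\xi|_*^2$. Set
\[
\mu=\lambda^{-1}+\Lambda\ge2,\qquad \sigma=|b|_*^2+|c|_*^2+|d|.
\]
Fix $p,q\in(1,\infty]$ with
\begin{equation}\label{eq:pq}
\frac1p+\frac1q<\frac2Q,\qquad\text{and define}\qquad \frac1{s_0}=\frac12-\frac1{2p},\qquad \frac1{\beta_*}=1+\frac1q-\frac2Q .
\end{equation}
Then $2\le s_0<2\beta_*$. With the averaged norms $\|h\|_{s,D}=(\fint_D|h|^s)^{1/s}$, the coefficients enter only through
\[
M(D,r)=\|\mu\|_{q,D}+\|\Lambda+r^2\sigma\|_{p,D},\qquad
k(D,r)=r\,\big\||f|_*\big\|_{2p,D}+r^2\|g\|_{p,D}.
\]
These are assumed finite on the domain of the equation.

\begin{definition}[Solutions]\label{def:sol}
A function $u\in L^{s_0}_\loc(D)$ with $Xu\in L^1_\loc(D)$ and $|Xu|_a\in L^2_\loc(D)$ is a \emph{subsolution} in $D$ if
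\begin{equation}\label{eq:sol}
X_0\Phi(u)+X^*\big(\Phi'(u)A\big)+\Phi''(u)\,A\cdot Xu\le\Phi'(u)\,S
\end{equation}
in the sense of distributions, for each nondecreasing $\Phi\in C^2(\R)$ with bounded $\Phi''$. A \emph{supersolution} satisfies the reverse inequality, and a \emph{solution} satisfies both.
\end{definition}

If $Xu,A\in L^2_\loc$, which is automatic for bounded $\mu$, then \eqref{eq:sol} just says that $Pu\le0$ in distributions; see Appendix~\ref{sec:spaces}.

Suprema and infima are essential ones. Unless stated otherwise, constants depend only on the vector fields, on $Q,p,q$, and on the sets and parameters fixed at the start of a statement. They do not depend on $u$ or on the coefficients.

\begin{thm}[Supremum bound]\label{thm:sup}
Let $K\subset\Omega$ be compact. There are $r_0,C,\kappa>0$ such that, for $x\in K$ and $r\le r_0$, each subsolution in $B=B(x,r)$ satisfies
\[
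\sup_{B(x,r/2)}u\le C\,M(B,r)^\kappa\big(\|u_+\|_{1,B}+k(B,r)\big).
\]
\end{thm}

Our main result is the following.

\begin{thm}[Harnack inequalities]\label{thm:harnack}
Let $K\subset\Omega$ be compact, $0<\delta<1$ and $1\le\beta<\beta_*$. There are $r_0,\theta,C>0$ with the following property. Suppose that $x\in K$, $r\le r_0$ and
\begin{equation}\label{eq:reach}
B(y,\delta r)\subset\cR_r(x).
\end{equation}
Put $D=B(x,2r)$. Then each supersolution $u\ge0$ in $D$ satisfies
\begin{equation}\label{eq:weak}
\|u\|_{\beta,B(x,\theta r)}\le e^{CM(D,r)}\Big(\inf_{B(y,\theta r)}u+k(D,r)\Big).
\end{equation}
If $u$ is a solution, the left side may be replaced by $\sup_{B(x,\theta r)}u$.
\end{thm}

Pairs satisfying \eqref{eq:reach} exist at every point and every small scale. By Lemma~\ref{lem:pairs}, there is $\delta_0>0$ such that either point can be prescribed when $\delta\le\delta_0$. For points at a fixed distance the geometry is described completely.

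\begin{thm}[Where the weak Harnack inequality holds]\label{thm:geometry}
Let $D\Subset\Omega$ be open, $x,y\in D$ and $1\le\beta<\beta_*$.
\begin{enumerate}
\item[(i)] If $x\prec_Dy$, there are neighbourhoods $U^-$ of $x$ and $U^+$ of $y$ and a constant $C$ such that each supersolution $u\ge0$ in $D$ satisfies
\[
\|u\|_{\beta,U^-}\le e^{CM(D,1)}\Big(\inf_{U^+}u+k(D,1)\Big).
\]
If $u$ is a solution, the left side may be replaced by $\sup_{U^-}u$.
\item[(ii)] If $x\not\prec_Dy$, there is a bounded $u\ge0$ which is a supersolution of \eqref{eq:model} in $D$ for every $a$, and for which $\int_{U^-}u>0=\inf_{U^+}u$ for all neighbourhoods $U^-,U^+\subset D$ of $x$ and $y$.
\end{enumerate}
\end{thm}

By a finite covering, (i) extends to compact sets $K^\pm$ with $x\prec_Dy$ for all $(x,y)\in K^-\times K^+$.

\begin{thm}[H\"older continuity]\label{thm:holder}
Let $q=\infty$ and $p>Q/2$. Let $D\Subset\Omega$ be open and $K\subset D$ compact. Each solution in $D$ has a continuous representative, and
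\[
|u(x)-u(y)|\le C\,d_X(x,y)^\alpha\big(\|u\|_{1,D}+k(D,1)\big)\qquad(x,y\in K).
\]
Here $\alpha=\exp(-C_0\|\mu\|_{L^\infty(D)})$. The constant $C_0$ is independent of the coefficients, and $C$ depends on them only through a bound for $M(D,1)$.
\end{thm}

The dependence on the coefficients in Theorems~\ref{thm:sup}--\ref{thm:geometry} is explicit. The dependence on the vector fields is not, since we use compactness of the family of rescaled fields.

\subsection{Application to hypoelliptic operators}

The theorems apply to kinetic equations with a drift $\partial_t+V(t,x,v)\cdot\nabla_x$ whenever the bracket condition holds. They also apply to stationary equations and to equations without drift.

A simple example is $X_0=\partial_t+v^2\partial_x$ and $X_1=\partial_v$ in $\R^3$, with $Q=7$. The variable $x$ cannot decrease along admissible curves, and the indicator function of $\{x>0\}$ is a supersolution of \eqref{eq:model}. So there is no weak Harnack inequality from the origin to $e^{r^2X_0}(0)$. This is why we use \eqref{eq:reach} in place of cylinders along the drift.

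For $q=\infty$ we have $\beta_*=Q/(Q-2)$. Truncations of the heat kernel show that \eqref{eq:weak} can fail for $\beta=\beta_*$. The solutions $e^{-\Lambda t}\cos x$ of $\partial_tu=\Lambda\partial_x^2u$ show that the factor $e^{CM}$ cannot be replaced by $e^{o(M)}$. We do not claim that \eqref{eq:pq} is optimal for finite $q$. For elliptic equations in $\R^N$, wider ranges than that of Trudinger \cite{Trudinger} are known \cite{BS,AAKT}.

\subsection{Comparison with literature}

Under H\"ormander's condition, Theorems~\ref{thm:sup} and~\ref{thm:harnack} remove the three hypotheses of \cite{DH}. They also remove the uniform lower bound on $a$ and the smallness of $f-bu$ and $g-du$, and they give an $L^\beta$ estimate at all scales. Suppose that the exponents in \cite[Hypothesis~1]{DH} obey the scaling relation $1/p_1=1/\gamma_1-1/Q$. Then the assumptions of \cite[Theorem~1]{DH} on $a,b,c,d$ imply ours, with $1/q=2/\gamma_1-1$ and $1/p=1-2/p_0$. For symmetric $a$ bounded from below, we need $a\in L^q$ with $q>Q$, where those assumptions require $q>2Q$. The cylinders of \cite{DH} include their final time, which is treated in Remark~\ref{rem:top}.

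Most other work on rough equations with drift uses an explicit structure. Besides \cite{WZ,GIMV} we mention \cite{GI,GM,NZ} for \eqref{eq:kolmogorov}, and \cite{ADGLMR} for Kolmogorov-type operators with arbitrarily many commutators. Dietert, Mouhot, Niebel and Zacher \cite{DMNZ} obtained the optimal exponent and the optimal constant for \eqref{eq:kolmogorov} with uniformly elliptic $a$. Theorem~\ref{thm:harnack} extends both to all H\"ormander systems. Citti, Manfredini and Sire \cite{CMS} consider homogeneous groups and symmetric uniformly elliptic $a$. They state a Harnack inequality whose constant depends on the solution, and deduce H\"older continuity. Subelliptic parabolic equations with $X_0=\partial_t$ are treated in \cite{CCR}. Nystr\"om \cite{Nystrom} allows an $A_2$ weight multiplying both the transport and the diffusion in \eqref{eq:kolmogorov}, a degeneracy which we do not cover.

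Harnack inequalities in terms of reachable sets go back to Bony \cite{Bony}. See \cite{KP} for smooth operators and \cite{AEP} for \eqref{eq:kolmogorov} with rough coefficients.

The use of trajectories for Poincar\'e inequalities is taken from \cite{GM,NZ,ADGLMR,DMNZ}, where the trajectories are constructed explicitly. We use the paths given by Krener's theorem \cite{Krener}, and move only smooth densities along them. Repeating this on all dyadic scales, in a directed form of the chaining argument of \cite{HK}, gives a pointwise potential estimate (Proposition~\ref{prop:potential}). This is the main new tool, and it replaces the fundamental solution. We then follow Moser \cite{Moser} and Bombieri and Giusti \cite{BG}, as in \cite{DMNZ}. The bounded logarithmic transform and its gain of a square root are used as in \cite{GI,DH}.

\section{Preliminaries}

All estimates are uniform for centres in a compact set $K$ and radii $r\le r_0\le1$. When needed, we replace $K$ by a compact neighbourhood and decrease $r_0$.

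\subsection{Scaling}

The $Y_j$ span $\R^N$. By this fact and the Jacobi identity, $[Y_i,Y_j]$ is a combination, with smooth coefficients, of the $Y_l$ with $\nu_l\le\nu_i+\nu_j$. The theorem of Nagel, Stein and Wainger \cite{NSW} therefore applies. We use it in the form given in \cite{Street} and \cite[Theorem~7.1]{SS}, after dilating the chart and replacing $r$ by a fixed multiple. For an $N$-tuple $I$ of indices, let $\nu(I)$ be the sum of the weights. Write $\BB_\tau=\BB(0,\tau)$.

\begin{thm}[Nagel--Stein--Wainger]\label{thm:NSW}
For $x\in K$ and $r\le r_0$ there is a diffeomorphism $\Theta=\Theta_{x,r}$ from $\BB_1$ onto an open subset of $\Omega$, with $\Theta(0)=x$, such that, uniformly in $x$ and $r$:
\begin{enumerate}
\item[(a)] $|B(x,r)|\approx\max_I|\det Y_I(x)|\,r^{\nu(I)}\approx|\det D\Theta|$ on $\BB_1$;
\item[(b)] $B(x,2r)\subset\Theta(\BB_{1/2})$ and $\Theta(\BB_1)\subset B(x,Cr)$;
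\item[(c)] the fields $Z_j=\Theta^*(r^{\nu_j}Y_j)$ are bounded in every $C^l(\BB_1)$, and $\max_I|\det Z_I|\ge c$ on $\BB_1$.
\end{enumerate}
\end{thm}

By (H), the maximum in (a) over the tuples with $\nu(I)\le Q$ is at least $cr^Q$. The other tuples can thus be ignored, and
\begin{equation}\label{eq:volume}
|B(x,\rho)|\ge c(\rho/r)^Q|B(x,r)|\qquad(0<\rho\le r\le r_0).
\end{equation}
In particular Lebesgue measure is locally doubling. The upper and lower bounds in (c) give
\begin{equation}\label{eq:balls}
B(\Theta(\omega),c\eps r)\subset\Theta(\BB(\omega,\eps))\subset B(\Theta(\omega),C\eps^{1/Q}r)
\qquad(\omega\in\BB_{1/2},\ \eps\le\tfrac14).
\end{equation}
Hence Euclidean cutoffs in the chart provide, for $0<\tau'<\tau\le2$, functions
\begin{equation}\label{eq:cutoff}
\eta\in C_c^\infty(B(x,\tau r);[0,1]),\qquad \eta=1\text{ on }B(x,\tau'r),\qquad r^{\nu_j}|Y_j\eta|\le C(\tau-\tau')^{-Q}.
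\end{equation}
By (c), any sequence of charts has a subsequence along which the $Z_j$ converge in $C^\infty_\loc(\BB_1)$. Each $Z_j$ is a commutator of $Z_0,\dots,Z_m$, so the limits of $Z_0,\dots,Z_m$ satisfy H\"ormander's condition. We call them a \emph{limit system}.

Let $\cD_L(x,r)$ be the set of probability densities $\phi\in C_c^\infty(B(x,r))$ with
\[
\phi+\sum_jr^{\nu_j}|Y_j\phi|\le L/|B(x,r)|.
\]
By \eqref{eq:cutoff}, this set is nonempty for a fixed $L=L_0$. By doubling,
\begin{equation}\label{eq:nest}
\cD_L(x',\rho)\subset\cD_{C(\eps)L}(x,r)\qquad\text{if }B(x',\rho)\subset B(x,r)\text{ and }\eps r\le\rho\le r.
\end{equation}
The functions $Z_j\log|\det D\Theta|=r^{\nu_j}(\divergence Y_j)\circ\Theta-\divergence Z_j$ are bounded. Together with (a) and (c) this gives
\begin{equation}\label{eq:pull}
\big\|(\phi\circ\Theta)\,|\det D\Theta|\big\|_{C^1}\le CL\qquad\text{for }\phi\in\cD_L(x,2r).
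\end{equation}

\subsection{Regular paths}

A \emph{path} follows finitely many fields $W_1,\dots,W_l\in\{X_0,\pm X_1,\dots,\pm X_m\}$ for positive times $t=(t_1,\dots,t_l)$. Starting at $x$, it ends at
\[
\Gamma_t(x)=e^{t_lW_l}\circ\dots\circ e^{t_1W_1}(x).
\]
The path is \emph{regular} if $\partial_t\Gamma_t(x)$ has rank $N$. A path containing a regular piece is regular. The next lemma is classical in control theory \cite{Krener}. We will also apply it to limit systems.

\begin{lemma}\label{lem:paths}
Let $X_0,\dots,X_m$ satisfy H\"ormander's condition on an open set $U$.
\begin{enumerate}
\item[(i)] Each point is the start, and also the end, of regular paths of arbitrarily small duration.
\item[(ii)] If $x\prec_Uy$, there is a regular path from $x$ to $y$ in $U$.
\item[(iii)] Given a regular path from $x$ to $y$ in $U$, choose $N$ of its times, denoted by $\tau$, such that $\partial_\tau\Gamma$ is invertible, and freeze the others. There are an arbitrarily small ball $T$ around the given $\tau$, a compact set $U_0\subset U$ and $\eps>0$ with the following property. If the fields are perturbed by at most $\eps$ in $C^2(U_0)$ and $x'\in\BB(x,\eps)$, then the paths from $x'$ with $\tau\in T$ stay in the interior of $U_0$, and $\tau\mapsto\Gamma_\tau(x')$ is a diffeomorphism from $T$ onto a set containing $\BB(y,\eps)$.
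\end{enumerate}
\end{lemma}

\begin{proof}
(i) Suppose that $t\mapsto\Gamma_t(x)$ embeds an open set of $l<N$ small positive times, starting with $l=0$. If all the $X_i$ were tangent to the image, so would be their commutators. Hence some $X_i$ is transversal at some point, and following it for a short time raises the rank to $l+1$. This gives regular paths from $x$. To obtain paths ending at $y$, apply this with $-X_0$ and reverse the path. Differentiating $\Gamma_t(\Gamma_t^{-1}(y))=y$ in $t$ shows that reversal preserves regularity.

(ii) Take a regular path ending at $y$, so short that it lies in the interior of $\overline{\cR^U(x)}$. As its times vary, the starting points $\Gamma_t^{-1}(y)$ fill an open subset $V$ of $\overline{\cR^U(x)}$. Endpoints of paths from $x$ in $U$ are dense in $\cR^U(x)$, because bounded controls are weak-$*$ limits of piecewise constant controls with one nonzero component at a time. So some path from $x$ ends in $V$, and we concatenate the two paths.

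(iii) This is the inverse function theorem, combined with the continuous dependence of flows and their derivatives on the data.
\end{proof}

\begin{lemma}\label{lem:pairs}
There is $\delta_0\in(0,1)$ such that for all $z\in K$ and $r\le r_0$ there are points $z^\pm$ with
\[
B(z^+,\delta_0r)\subset\cR_r(z)\qquad\text{and}\qquad B(z,\delta_0r)\subset\cR_r(z^-).
\]
\end{lemma}

\begin{proof}
Suppose that the first assertion fails at $(z_n,r_n)$ for $\delta_0=1/n$. Pass to a limit system of the charts $\Theta_n=\Theta_{z_n,r_n}$. It has a regular path in $\BB_{1/4}$, of duration less than $1/2$, from $0$ to some $\omega$. By Lemma~\ref{lem:paths}(iii), for large $n$ all points of a fixed ball $\BB(\omega,\eps)$ are reached from $0$ by paths of the $n$th rescaled system of duration at most $1$. Thus $\Theta_n(\BB(\omega,\eps))\subset\cR_{r_n}(z_n)$, and \eqref{eq:balls} gives a contradiction. For the second assertion, use a regular path ending at $0$.
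\end{proof}

\subsection{Normalising the equation}

To work at scale $r$, we multiply $X_1,\dots,X_m,b,c,f$ by $r$ and $X_0,d,g$ by $r^2$. This multiplies $P$ by $r^2$, keeps the divergences of the fields bounded, and removes $r$ from the formulas for $M$ and $k$. We call this \emph{normalising at scale $r$}.

The source terms can be absorbed by a composition, as in \cite[Section~2]{DH}.

\begin{lemma}\label{lem:reduce}
Normalise at scale $r$ and let $k>k(D,r)$. If $u\ge0$ is a supersolution in $D$, put $\bar u=u+k$. If $u$ is a subsolution, put $\bar u=\Psi(u)$, where $\Psi$ is smooth and convex with
\[
\Psi=k\text{ on }(-\infty,0],\qquad \Psi(z)=z\text{ for }z\ge2k,\qquad \Psi''\le1/k .
\]
Then $\bar u\ge k$ is a supersolution, respectively a subsolution, for an operator with the same $a$, with $f=0$ and $g=0$, and with $M(D,r)$ multiplied by at most an absolute constant. Moreover $u\le\bar u\le u_++k$.
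\end{lemma}

\begin{proof}
In the first case take $\bar b=(bu-f)/\bar u$ and $\bar d=(du-g)/\bar u$. In the second case apply \eqref{eq:sol} to $\Phi\circ\Psi$ and use $-A\cdot Xu\le\frac14|bu-f|_*^2$. This gives \eqref{eq:sol} for $\bar u$, with
\[
\bar b=\frac{\Psi'(u)(bu-f)}{\bar u},\qquad
\bar d=\frac{\Psi'(u)(du-g)+\frac14\Psi''(u)|bu-f|_*^2}{\bar u}.
\]
Here $0\le u\le\bar u$ where $\Psi'(u)\ne0$, and $u\le2k$ where $\Psi''(u)\ne0$. In both cases $\bar\sigma\le C(\sigma+|f|_*^2/k^2+|g|/k)$, so $\|\bar\sigma\|_{p,D}\le C(\|\sigma\|_{p,D}+1)$. Finally $M\ge2$.
\end{proof}

We also use the standard iteration lemma \cite[Lemma~6.1]{Giusti}. If $\varphi\ge0$ is bounded on $[\tau_0,\tau_1]$, then
\begin{equation}\label{eq:iter}
\varphi(\tau')\le\tfrac34\varphi(\tau)+E(\tau-\tau')^{-\kappa}\ \text{ for all }\tau'<\tau
\quad\Longrightarrow\quad \varphi(\tau_0)\le C(\kappa)E(\tau_1-\tau_0)^{-\kappa}.
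\end{equation}

\section{Sobolev and Poincar\'e inequalities}

The rough coefficients play no role in this section. We consider functions with
\begin{equation}\label{eq:star}
v,Xv,F,G\in L^1_\loc,\qquad X_0v\ge\sum_{i=1}^mX_iF_i-G\quad\text{in distributions}.
\end{equation}
This condition is invariant under changes of coordinates. An inequality $X_0v+X^*F\ge-G$ is of this form after adding $C|F|$ to $G$. We abbreviate
\[
E_r=r|Xv|+r|F|+r^2|G|.
\]

\subsection{Transport of smooth densities}

\begin{lemma}\label{lem:transport}
Let $X_0,\dots,X_m$ satisfy H\"ormander's condition on $U$, and let $x\prec_Uy$. There are $\eps,C>0$ and a compact set $U_0\subset U$ such that
\begin{equation}\label{eq:transport}
\int v\phi-\int v\psi\le C\|\phi\|_{C^1}\|\psi\|_{C^1}\int_{U_0}E_1
\end{equation}
whenever \eqref{eq:star} holds in $U$, and $\phi\in C_c^\infty(\BB(x,\eps))$ and $\psi\in C_c^\infty(\BB(y,\eps))$ are probability densities. The same $\eps,C,U_0$ work for all smooth systems within distance $\eps$ of the given one in $C^2(U_0)$.
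\end{lemma}

\begin{proof}
Take $T,U_0,\eps$ from Lemma~\ref{lem:paths}(ii) and (iii). For $\tau\in T$ let
\[
\varphi^\tau(x')=\phi(x')\,\psi(\Gamma_\tau(x'))\,|\det\partial_\tau\Gamma_\tau(x')|.
\]
This is a smooth nonnegative function of $x'$, with $\|\varphi^\tau\|_{C^1}\le C\|\phi\|_{C^1}\|\psi\|_{C^1}$. The substitution $y'=\Gamma_\tau(x')$ at fixed $x'$ gives
\[
\int v\phi-\int v\psi=\int_T\int\varphi^\tau(x')\big[v(x')-v(\Gamma_\tau(x'))\big]\dd x'\dd\tau .
\]
Fix $\tau$, and let $\varphi_s$ be the density obtained by pushing $\varphi^\tau$ forward along the path up to time $s$. It is smooth, nonnegative and supported in $U_0$, and $\|\varphi_s\|_{C^1}\le C\|\varphi^\tau\|_{C^1}$. While the path follows $W$ we have $\partial_s\varphi_s=W^*\varphi_s$, so that
\[
\frac{\mathrm d}{\mathrm ds}\int v\varphi_s=\langle Wv,\varphi_s\rangle .
\]
For $W=\pm X_i$ with $i\ge1$, this is at least $-\|\varphi_s\|_\infty\int_{U_0}|Xv|$. For $W=X_0$, by \eqref{eq:star} it is at least
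\[
\sum_i\int F_i\,X_i^*\varphi_s-\int G\varphi_s\ge-C\|\varphi_s\|_{C^1}\int_{U_0}(|F|+|G|).
\]
Integration in $s$ and $\tau$ proves \eqref{eq:transport}. Only $C^2$ bounds of the fields on $U_0$ were used.
\end{proof}

The stability in this lemma makes it uniform over all scales.

\begin{lemma}\label{lem:uniform}
Given $\delta\in(0,1)$, there are $\eps\in(0,\frac14)$ and $C$ with the following property. Let $x\in K$, $r\le r_0$ and $B(y,\delta r)\subset\cR_r(x)$, and let \eqref{eq:star} hold in $B(x,3r/2)$. Then
\[
\int v\phi-\int v\psi\le CL^2\fint_{B(x,3r/2)}E_r\qquad\text{for }\phi\in\cD_L(x,\eps r),\ \psi\in\cD_L(y,\eps r).
\]
\end{lemma}

\begin{proof}
We claim that \eqref{eq:transport} holds in the chart $\Theta=\Theta_{x,r}$, for the fields $Z_0,\dots,Z_m$ and the points $0$ and $\Theta^{-1}(y)$, with the integral taken over $\Theta^{-1}(B(x,3r/2))$ and with constants $\eps_1,C_1$ independent of $x,y,r$.

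Otherwise there are $(x_n,y_n,r_n)$ for which it fails with $\eps_1=1/n$ and $C_1=n$. Pass to a subsequence such that the rescaled fields converge to a limit system and $\omega_n=\Theta_n^{-1}(y_n)\to\omega$. Put $S_n=\Theta_n^{-1}(\cR_{r_n}(x_n))\subset\BB_{1/2}$. This is the set of endpoints of the curves of the $n$th system from $0$ with controls $0\le h_0\le1$ and $|h_i|\le1$. Let $S_\infty$ be the corresponding set for the limit system. These curves stay in $S_n$, respectively $S_\infty$, since a control can be switched off at any time. By Gronwall's lemma, curves with the same control converge, uniformly in the control. Hence $S_n\to S_\infty$ in Hausdorff distance.

By \eqref{eq:balls}, $S_n$ contains a ball $\BB(\omega_n,c_\delta)$ of fixed radius. Thus $\BB(\omega,c_\delta)\subset\overline{S_\infty}$. Let $U$ be a small Euclidean neighbourhood of $\overline{S_\infty}$. Then $0\prec_U\omega$ for the limit system. Since $d_X(x_n,\cdot)\le r_n$ on $\Theta_n(S_n)$, the inclusion \eqref{eq:balls} shows that $\Theta_n(U)\subset B(x_n,3r_n/2)$ for large $n$, if $U$ is small enough. Lemma~\ref{lem:transport} for the limit system now contradicts the choice of the sequence. This proves the claim.

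By \eqref{eq:balls}, we can choose $\eps$ so that $B(x,\eps r)$ and $B(y,\eps r)$ correspond to subsets of the Euclidean balls of radius $\eps_1$ in the claim. In the chart, \eqref{eq:star} holds with $rF$ and $r^2G$ in place of $F$ and $G$. The result follows from \eqref{eq:nest}, \eqref{eq:pull} and Theorem~\ref{thm:NSW}(a).
\end{proof}

\subsection{The potential estimate}

Define
\[
I_r(x)=\sum_{j\ge0}\fint_{B(x,2^{-j}r)}E_{2^{-j}r}.
\]

\begin{prop}\label{prop:potential}
There are $L_1,C$ such that the following holds. Let \eqref{eq:star} hold in an open set $D$, let $x\in K$ be a Lebesgue point of $v$ for the metric $d_X$, and let $r\le r_0$ with $B(x,r)\subset D$. Then
\[
\inf_{\phi\in\cD_{L_1}(x,r)}\int v\phi-CI_r(x)\ \le\ v(x)\ \le\ \sup_{\phi\in\cD_{L_1}(x,r)}\int v\phi+CI_r(x).
\]
\end{prop}

By doubling, almost every point is such a Lebesgue point.

\begin{proof}
Take $\delta_0$ from Lemma~\ref{lem:pairs}, and $\eps$ from Lemma~\ref{lem:uniform} for $\delta=\delta_0$. Put $\rho_j=2^{-j-2}r$ and fix $n$. Starting from $z_{n+1}=x$, choose successively $z_n,\dots,z_0$ with
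\[
B(z_j,\delta_0\rho_j)\subset\cR_{\rho_j}(z_{j+1}).
\]
Then $d_X(x,z_j)\le2\rho_j$, and so $B(z_{j+1},3\rho_j/2)\subset B(x,2^{-j}r)$.

Pick any $\phi_j\in\cD_{L_0}(z_j,\eps\rho_j)$ for $0\le j\le n+1$. By \eqref{eq:nest}, $\phi_{j+1}\in\cD_{CL_0}(z_{j+1},\eps\rho_j)$. Lemma~\ref{lem:uniform} and doubling give
\[
\int v\phi_{j+1}-\int v\phi_j\le C\fint_{B(x,2^{-j}r)}E_{2^{-j}r}.
\]
The constant does not grow with the number of steps, because the target density $\phi_j$ is chosen freely at each step. Summing over $j$ gives $\int v\phi_{n+1}\le\int v\phi_0+CI_r(x)$. By \eqref{eq:nest}, $\phi_0\in\cD_{L_1}(x,r)$ for a fixed $L_1$. As $n\to\infty$ we have $\int v\phi_{n+1}\to v(x)$, which proves the upper bound.

The function $-v$ satisfies \eqref{eq:star} with the drift $-X_0$. Reversing the drift changes neither (H), nor the balls, nor the classes $\cD_L$. The upper bound for $-v$ is the lower bound for $v$.
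\end{proof}

\begin{lemma}[Sobolev inequality]\label{lem:sobolev}
Let $1\le\gamma,\gamma_0\le s<\infty$ with $\frac1\gamma-\frac1s<\frac1Q$ and $\frac1{\gamma_0}-\frac1s<\frac2Q$. Let $z\in K$ and $r\le r_0$. Suppose that $v,F,G$ have compact support in $B=B(z,r)$, and that $v$ or $-v$ satisfies \eqref{eq:star}. Then
\[
\|v\|_{s,B}\le C\big(\|v\|_{1,B}+r\|Xv\|_{\gamma,B}+r\|F\|_{\gamma,B}+r^2\|G\|_{\gamma_0,B}\big).
\]
\end{lemma}

\begin{proof}
Extend all functions by zero. Proposition~\ref{prop:potential} gives $|v|\le C\|v\|_{1,B}+CI_r$ almost everywhere in $B$. For $\rho\le r$ and $h$ supported in $B$, put $h_\rho(x)=\fint_{B(x,\rho)}|h|$. Jensen's inequality, Fubini's theorem and doubling give $\|h_\rho\|_{\gamma,B}\le C\|h\|_{\gamma,B}$. By \eqref{eq:volume}, also $\sup_Bh_\rho\le C(r/\rho)^{Q/\gamma}\|h\|_{\gamma,B}$. Therefore
\[
\|h_\rho\|_{s,B}\le C(r/\rho)^{Q(1/\gamma-1/s)}\|h\|_{\gamma,B},
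\]
and likewise with $\gamma_0$. Under the stated conditions the series defining $I_r$ converges geometrically in $L^s(B)$.
\end{proof}

The next definition collects what the proof of the weak Harnack inequality needs from the geometry.

\begin{definition}\label{def:link}
The pair $(x,y)$ is \emph{$H$-linked in $D$ at scale $\rho$} if the following hold. First,
\[
B(x,2\rho)\cup B(y,2\rho)\subset D,\qquad |D|\le H\min\{|B(x,\rho)|,|B(y,\rho)|\}.
\]
Second, there is $\zeta\in C_c^\infty(D;[0,1])$ with $\rho|X\zeta|+\rho^2|X_0\zeta|\le H$ such that \eqref{eq:star} in $D$ implies
\begin{equation}\label{eq:poincare}
\fint_{B(x,\rho)}\fint_{B(y,\rho)}\big(v(x')-v(y')\big)_+\dd y'\dd x'\le H\fint_D\zeta^2E_\rho .
\end{equation}
\end{definition}

\begin{prop}[Poincar\'e inequality]\label{prop:poincare}
(i) If $x\in K$, $r\le r_0$ and \eqref{eq:reach} holds, then $(x,y)$ is $H$-linked in $B(x,2r)$ at scale $\eps r/2$. Here $\eps$ is as in Lemma~\ref{lem:uniform}, and $H$ is independent of $x,y,r$.

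(ii) If $x\prec_Dy$ with $D\Subset\Omega$, then for each sufficiently small $\rho$ there is $H$ such that $(x,y)$ is $H$-linked in $D$ at scale $\rho$.
\end{prop}

\begin{proof}
For almost all $x'\in B(x,\rho)$ and $y'\in B(y,\rho)$, Proposition~\ref{prop:potential} and \eqref{eq:nest} give
\[
v(x')-v(y')\le\sup_{\phi,\psi}\int v(\phi-\psi)+CI_\rho(x')+CI_\rho(y'),
\]
where $\phi\in\cD_{CL_1}(x,2\rho)$ and $\psi\in\cD_{CL_1}(y,2\rho)$. By Fubini's theorem, $\fint_{B(x,\rho)}I_\rho\le C\fint_{B(x,2\rho)}E_\rho$, and similarly at $y$.

In case (i), bound the supremum by Lemma~\ref{lem:uniform}, and take $\zeta$ from \eqref{eq:cutoff} with $\tau'=3/2$ and $\tau=2$. In case (ii), take $\rho$ so small that the two balls of radius $2\rho$ are relatively compact in the Euclidean balls of Lemma~\ref{lem:transport}, and use that lemma. The densities are bounded in $C^1$ because $\rho$ is fixed. Choose $\zeta=1$ on $U_0$ and on both balls.
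\end{proof}

\section{Local supremum bound}\label{sec:sup}

Fix $z\in K$ and $r\le r_0$, and normalise at scale $r$. Write $B_\tau=B(z,\tau r)$. In this section, integrals and norms are taken with respect to $\mathrm dx/|B_1|$. We assume that
\begin{equation}\label{eq:reduced}
f=0,\qquad g=0,\qquad u\ge k>0,\qquad M\ge M(B_1,r).
\end{equation}
Fix $s_1$ with $s_0<s_1<2\beta_*$, and put $\chi=s_1/s_0>1$.

\begin{lemma}[Gain of integrability]\label{lem:gain}
Fix $\alpha_0\in(0,\frac12)$. Suppose that $u$ is a subsolution in $B_1$ and $\alpha\ge1$, or that $u$ is a supersolution in $B_1$ and $0\ne\alpha\le\alpha_0$. Then, for $\frac14\le\tau'<\tau<1$,
\[
\|u^\alpha\|_{L^{s_1}(B_{\tau'})}\le C\,\frac{(1+|\alpha|M)^2}{(\tau-\tau')^{2Q}}\,\|u^\alpha\|_{L^{s_0}(B_\tau)} .
\]
\end{lemma}

\begin{proof}
Let $w=\Psi(u)$, where $\Psi(u)=u^\alpha$ for supersolutions and $\Psi(u)=u^\alpha(1+u/n)^{1-\alpha}$ for subsolutions. In the second case $w\uparrow u^\alpha$ as $n\to\infty$, so it suffices to prove the estimate for $w$, uniformly in $n$. Both $\Psi$ and $\Psi^2$ are strictly monotone with bounded second derivative on $[k,\infty)$. Up to sign they can thus be used in \eqref{eq:sol}.

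Put $\iota=-1$ if $0<\alpha\le\alpha_0$, and $\iota=1$ otherwise. Define
\[
\ell=\frac{Xu}u,\qquad \vartheta=\frac{u\Psi'(u)}{\Psi(u)},\qquad \omega=\frac{u^2\Psi''(u)}{\Psi(u)},\qquad e=2\iota(\omega+\vartheta^2).
\]
Then $Xw=\vartheta w\ell$, and \eqref{eq:sol} for $\Psi$ and $\Psi^2$ reads
\begin{align}
\iota\big[X_0w+X^*\big(\vartheta w(a\ell+b)\big)\big]+\iota\omega w\,(a\ell+b)\cdot\ell&\le\iota\vartheta w\,(c\cdot\ell+d),\label{eq:w}\\
\iota\big[X_0w^2+X^*\big(2\vartheta w^2(a\ell+b)\big)\big]+ew^2(a\ell+b)\cdot\ell&\le2\iota\vartheta w^2(c\cdot\ell+d).\label{eq:w2}
\end{align}
For supersolutions, $\vartheta=\alpha$, $\omega=\alpha(\alpha-1)$ and $e=2|\alpha||2\alpha-1|$. For subsolutions,
\[
\vartheta=\frac{\alpha+u/n}{1+u/n}\in[1,\alpha],\qquad \omega=\frac{\alpha(\alpha-1)}{(1+u/n)^2}.
\]
So in all cases
\begin{equation}\label{eq:signs}
\iota\omega\ge0,\qquad |\vartheta|\le|\alpha|,\qquad |\vartheta|\le Ce,\qquad |\omega|+e\le C(|\alpha|+\alpha^2).
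\end{equation}
Abbreviate $R=1+|\alpha|M$, $\Delta=(\tau-\tau')^{-Q}$ and $\mathcal N=\|w\|_{L^{s_0}(B_\tau)}$. Note that $(|\alpha|+\alpha^2)M\le R^2$. Let $\eta$ be the cutoff \eqref{eq:cutoff}.

\step{Step 1: energy estimate.}
Test \eqref{eq:w2} with $\eta^2$ and use $|a\ell+b|\le\sqrt\Lambda\,(|\ell|_a+|b|_*)$. By \eqref{eq:signs} we have $\vartheta^2\le C|\alpha|e$. Young's inequality therefore absorbs the terms linear in $\ell$, and
\[
\int\eta^2ew^2|\ell|_a^2\le C\int_{B_\tau}w^2\Big(|X_0^*\eta^2|+|\alpha|\Lambda|X\eta|^2+(|\alpha|+\alpha^2)\sigma\Big)\le CR^2\Delta^2\mathcal N^2 .
\]
The left side is finite because $w/u$ is bounded. Since $|Xw|_a^2\le C|\alpha|ew^2|\ell|_a^2$ and $|\alpha|M\le R$, we obtain
\begin{equation}\label{eq:energy}
M\int\eta^2|Xw|_a^2\le CR^3\Delta^2\mathcal N^2 .
\end{equation}

\step{Step 2: Sobolev inequality.}
In \eqref{eq:w} use $\iota\omega\ge0$ and $(a\ell+b)\cdot\ell\ge-\frac14|b|_*^2$. This gives $\iota[X_0w+X^*F]\le G$, where
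\[
F=aXw+\vartheta wb,\qquad G=|c|_*|Xw|_a+C(|\alpha|+\alpha^2)\sigma w .
\]
We have $|Xw|+|F|\le C\sqrt\mu\,(|Xw|_a+|\alpha|\sqrt\sigma\,w)$. Let
\[
\frac1\gamma=\frac12+\frac1{2q},\qquad \frac1{\gamma_0}=\frac12+\max\Big\{\frac1{2p},\frac1{2q}\Big\}.
\]
H\"older's inequality and \eqref{eq:energy} give
\[
\|\eta Xw\|_{L^\gamma}+\|\eta F\|_{L^\gamma}+\|\eta G\|_{L^{\gamma_0}}\le CR^2\Delta\,\mathcal N .
\]
The function $v=\eta^2w$ satisfies $Xv=\eta^2Xw+2\eta wX\eta$ and
\[
\iota\big[X_0v+X^*(\eta^2F)\big]\le\eta^2G+2\eta|X\eta||F|+2\eta|X_0\eta|\,w .
\]
The condition $s_1<2\beta_*$ says that $\frac1\gamma-\frac1{s_1}<\frac1Q$. Since $\frac1{2p}<\frac1Q$, also $\frac1{\gamma_0}-\frac1{s_1}<\frac2Q$. Lemma~\ref{lem:sobolev} now yields $\|v\|_{L^{s_1}}\le CR^2\Delta^2\mathcal N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sup}]
By Lemma~\ref{lem:reduce} we may assume \eqref{eq:reduced}. Apply Lemma~\ref{lem:gain} with $\alpha_j=\chi^j$ between the radii $\tau_j=\tau'+2^{-j}(\tau-\tau')$ and $\tau_{j+1}$. Take the power $1/\alpha_j$ of the $j$th inequality and multiply. Since $\sum_j(1+j)\chi^{-j}<\infty$, we get
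\[
\sup_{B_{\tau'}}u\le\Big(\frac{CM}{\tau-\tau'}\Big)^\kappa\|u\|_{L^{s_0}(B_\tau)}<\infty .
\]
Interpolation between $L^1$ and $L^\infty$ and Young's inequality give
\[
\sup_{B_{\tau'}}u\le\frac34\sup_{B_\tau}u+C\Big(\frac{M}{\tau-\tau'}\Big)^{\kappa s_0}\|u\|_{L^1(B_1)} .
\]
Apply \eqref{eq:iter} on $[\frac12,\frac34]$, undo Lemma~\ref{lem:reduce}, and let $k\downarrow k(B_1,r)$.
\end{proof}

\section{Weak Harnack inequality}

We first show that the large positive and negative powers of a supersolution are controlled by the small ones. We then compare the small powers near $x$ and near $y$ through the logarithm. The first two lemmas use the notation of Section~\ref{sec:sup}.

\begin{lemma}\label{lem:reverse}
Let $u$ be a supersolution in $B_1$ satisfying \eqref{eq:reduced}, and let $1\le\beta<\beta_*$. Let $(U,\bar\beta)$ be either $(u,\beta)$ or $(1/u,\infty)$. Then, for $0<s\le1/M$ and $\frac14\le\tau'<\tau<1$,
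\begin{equation}\label{eq:reverse}
\|U\|_{L^{\bar\beta}(B_{\tau'})}\le\big(C(\tau-\tau')^{-\kappa}\big)^{1/s}\|U\|_{L^s(B_\tau)} ,
\end{equation}
where $C$ and $\kappa$ do not depend on $s$ or $M$.
\end{lemma}

\begin{proof}
Choose $s_1>2\beta$ and $\alpha_0=\beta/s_1$. For $U=1/u$, use Lemma~\ref{lem:gain} with $\alpha_j=-\chi^js/s_0$ for $j\ge0$. For $U=u$, choose $n\ge1$ with $s'=\beta\chi^{-n}\in(s/\chi,s]$. Use $\alpha_j=\chi^js'/s_0\le\alpha_0$ for $0\le j<n$, starting from $\|u\|_{L^{s'}}\le\|u\|_{L^s}$. In both cases
\[
1+|\alpha_j|M\le2\chi^j,\qquad 1/|\alpha_j|\le s_1\chi^{-j}/s .
\]
With the radii $\tau_j$ used above, the product of the constants is at most
\[
\prod_{j\ge0}\Big(C\chi^{2j}4^{jQ}(\tau-\tau')^{-2Q}\Big)^{s_1\chi^{-j}/s}\le\big(C(\tau-\tau')^{-\kappa}\big)^{1/s}.\qedhere
\]
\end{proof}

We need the lemma of Bombieri and Giusti \cite{BG,Moser} with a weaker decay of the level sets than usual, so we include its proof.

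\begin{lemma}\label{lem:BG}
Let $M\ge1$ and $\bar\beta\in[1,\infty]$. Suppose that $U>0$ belongs to $L^{\bar\beta}(B_{1/2})$, satisfies \eqref{eq:reverse} for $0<s\le1/M$, and that
\[
|B_1\cap\{\log U>h\}|\le C(M/h)^{1/4}|B_1|\qquad\text{for all }h>0 .
\]
Then $\|U\|_{L^{\bar\beta}(B_{1/4})}\le e^{C'M}$, where $C'$ depends only on $C$ and $\kappa$.
\end{lemma}

\begin{proof}
Replacing $(U,\bar\beta)$ by $(U^{1/M},M\bar\beta)$, we may assume that $M=1$. Put $\varphi(\tau)=\log_+\|U\|_{L^{\bar\beta}(B_\tau)}$ for $\frac14\le\tau\le\frac12$. Suppose that $\varphi=\varphi(\tau)\ge3$, and take $s=(\log\varphi)/(4\varphi)\le\frac12$. Split $B_\tau$ at the level $\log U=\varphi/2$ and use H\"older's inequality on the upper part. Since $1-s/\bar\beta\ge\frac12$,
\[
\int_{B_\tau}U^s\le e^{s\varphi/2}+Ce^{s\varphi}\varphi^{-1/8}=(1+C)\,e^{s\varphi/2}.
\]
Then \eqref{eq:reverse} gives, with a new constant $C\ge2$,
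\[
\varphi(\tau')\le\varphi\Big(\frac12+\frac{4\log\big(C(\tau-\tau')^{-\kappa}\big)}{\log\varphi}\Big).
\]
This is at most $\frac34\varphi$ if $\varphi\ge(C(\tau-\tau')^{-\kappa})^{16}$. Otherwise we use $\varphi(\tau')\le\varphi(\tau)$. In either case
\[
\varphi(\tau')\le\tfrac34\varphi(\tau)+C^{16}(\tau-\tau')^{-16\kappa},
\]
and \eqref{eq:iter} applies.
\end{proof}

\begin{prop}\label{prop:weak}
Let $1\le\beta<\beta_*$ and $H\ge1$. Let $D\subset K$ be open, and let $(x,y)$ be $H$-linked in $D$ at scale $\rho\le r_0$. Then each supersolution $u\ge0$ in $D$ satisfies
\[
\|u\|_{\beta,B(x,\rho/4)}\le e^{CM(D,\rho)}\Big(\inf_{B(y,\rho/4)}u+k(D,\rho)\Big).
\]
If $u$ is a solution, the left side may be replaced by $\sup_{B(x,\rho/8)}u$.
\end{prop}

\begin{proof}
Normalise at scale $\rho$. By Lemma~\ref{lem:reduce} we may assume that $f=0$, $g=0$ and $u\ge k>0$. Put $M=H\,M(D,\rho)$, so that \eqref{eq:reduced} holds on both $B^-=B(x,\rho)$ and $B^+=B(y,\rho)$. For $l>0$ define
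\[
m^-(l)=\frac{|B^-\cap\{u\ge l\}|}{|B^-|},\qquad m^+(l)=\frac{|B^+\cap\{u\le l\}|}{|B^+|}.
\]

\step{Step 1: logarithmic estimate.}
We show that
\begin{equation}\label{eq:product}
m^-(le^h)\,m^+(l)\le C\sqrt{M/h}\qquad\text{for all }l,h>0 .
\end{equation}
We may assume that $h\ge2M\ge4$. Let
\[
V=\Phi(u)=\log\frac{u+l}{u+le^h}\in[-h,0],\qquad \vartheta=u\Phi'(u),\qquad e=-u^2\Phi''(u).
\]
From
\[
\Phi'=\frac1{u+l}-\frac1{u+le^h},\qquad -\Phi''=\frac1{(u+l)^2}-\frac1{(u+le^h)^2}
\]
we see that $\vartheta>0$ and $\vartheta^2\le e\le1$. With $\ell=Xu/u$ we have $XV=\vartheta\ell$. Put $F=aXV+\vartheta b$. The supersolution property and Young's inequality give
\begin{equation}\label{eq:log}
X_0V+X^*F\ge e\,(a\ell+b)\cdot\ell+\vartheta\,(c\cdot\ell+d)\ge\tfrac12|XV|_a^2-\sigma .
\end{equation}
Test this with $\zeta^2$, where $\zeta$ is as in Definition~\ref{def:link}. Since $|V|\le h$ and $|F|\le\sqrt\Lambda\,(|XV|_a+\sqrt\sigma)$, we get
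\[
\fint_D\zeta^2|XV|_a^2\le C\fint_D(h+\Lambda+\sigma)\le Ch .
\]
By the Cauchy--Schwarz inequality and $\fint_D\mu\le M$,
\[
\fint_D\zeta^2\big(|XV|+|F|+\sigma\big)\le C\big(\sqrt{Mh}+M\big)\le C\sqrt{Mh}.
\]
By \eqref{eq:log}, $V$ satisfies \eqref{eq:star} with $G=\sigma+C|F|$. So the left side of \eqref{eq:poincare} for $V$ is at most $C\sqrt{Mh}$. On the other hand, if $u(x')\ge le^h$ and $u(y')\le l$, then
\[
V(x')-V(y')\ge h-2\log2\ge h/2 .
\]
This proves \eqref{eq:product}.

\step{Step 2: choice of a level.}
The function $m^-$ decreases from $1$ to $0$, and $m^+$ increases from $0$ to $1$. Hence $l_0=\sup\{l:m^-(l)\ge m^+(l)\}$ is positive and finite. By monotonicity and \eqref{eq:product},
\begin{align*}
m^-(le^h)^2&\le m^-(le^h)\,m^+(l)\le C\sqrt{M/h}&&\text{for }l>l_0,\\
m^+(le^{-h})^2&\le m^+(le^{-h})\,m^-(l)\le C\sqrt{M/h}&&\text{for }l<l_0 .
\end{align*}
Letting $l\to l_0$, we find that $u/l_0$ on $B^-$ and $l_0/u$ on $B^+$ satisfy the level set assumption of Lemma~\ref{lem:BG}.

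\step{Step 3: conclusion.}
Lemma~\ref{lem:reverse} provides the other assumptions of Lemma~\ref{lem:BG}, including the finiteness of the norms. Therefore
\[
\|u\|_{\beta,B(x,\rho/4)}\le e^{CM}l_0\qquad\text{and}\qquad l_0\le e^{CM}\inf_{B(y,\rho/4)}u .
\]
Undo Lemma~\ref{lem:reduce} and let $k\downarrow k(D,\rho)$ to obtain the first assertion. For solutions, combine it with Theorem~\ref{thm:sup} on $B(x,\rho/4)$, using $CM^\kappa\le e^{CM}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:harnack}]
Combine Propositions~\ref{prop:poincare}(i) and~\ref{prop:weak}, with $\rho=\eps r/2$ and $\theta=\eps/16$. Here $M(D,\rho)\le M(D,r)$ and $k(D,\rho)\le k(D,r)$, and the doubling constant is absorbed in $e^{CM}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geometry}]
Part (i) follows in the same way from Proposition~\ref{prop:poincare}(ii).

For (ii), let $O$ be the set of endpoints of regular paths from $x$ in $D$, and let $u$ be its indicator function. The set $O$ is open, and $x\in\overline O$ by Lemma~\ref{lem:paths}(i). Prolonging a regular path keeps it regular. So, locally in $D$, we have $u\circ e^{sW}\ge u$ for small $s>0$ and $W\in\{X_0,\pm X_1,\dots,\pm X_m\}$. It follows that $Xu=0$ and $X_0u\ge0$. Since $\Phi(u)=\Phi(0)+(\Phi(1)-\Phi(0))u$, the function $u$ is a supersolution of \eqref{eq:model} for every $a$.

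Every neighbourhood of $x$ meets $O$ in a set of positive measure. As $O\subset\cR^D(x)$ and $x\not\prec_Dy$, every neighbourhood of $y$ contains a nonempty open set on which $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:holder}]
Put $\mu_0=\|\mu\|_{L^\infty(D)}$ and $\mathcal N=\|u\|_{1,D}+k(D,1)$. Theorem~\ref{thm:sup} for $\pm u$ gives $|u|\le C\mathcal N$ near $K$.

Let $y$ be near $K$ and let $r$ be small. By Lemma~\ref{lem:pairs} there is $x$ with $B(y,\delta_0r)\subset\cR_r(x)$. Then $D'=B(x,2r)\subset B(y,4r)$. Let $u^-$ and $u^+$ be the infimum and the supremum of $u$ on $B(y,4r)$. The functions $u-u^-$ and $u^+-u$ are nonnegative solutions in $D'$, with $(f,g)$ replaced by $(f-u^-b,\,g-u^-d)$ and $(u^+b-f,\,u^+d-g)$, respectively.

Since $|D'|\ge cr^Q$ and $p>Q/2$, both equations satisfy
\[
M(D',r)\le2\mu_0+1,\qquad k(D',r)\le C\,r^{1-Q/(2p)}\mathcal N
\]
for $r$ small in terms of $M(D,1)$. Apply Theorem~\ref{thm:harnack} with $\beta=1$ and $\delta=\delta_0$ to both functions, and add the two inequalities. The left sides add up to $u^+-u^-$, and we obtain
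\[
\osc_{B(y,\theta r)}u\le\big(1-e^{-C_1\mu_0}\big)\osc_{B(y,4r)}u+C\,r^{1-Q/(2p)}\mathcal N ,
\]
with $C_1$ and $\theta$ independent of the coefficients. Iteration gives $\osc_{B(y,r)}u\le Cr^\alpha\mathcal N$ for
\[
\alpha\le\frac12\min\Big\{\frac{e^{-C_1\mu_0}}{\log(4/\theta)},\ 1-\frac Q{2p}\Big\}.
\]
Since $\mu_0\ge2$, the choice $\alpha=e^{-C_0\mu_0}$ is allowed for $C_0$ large.
\end{proof}

\appendix

\section{Notes on function spaces}\label{sec:spaces}

All terms in \eqref{eq:sol} are well defined. Indeed $u\in L^{s_0}_\loc$ gives $\sqrt{\Lambda+\sigma}\,u\in L^2_\loc$, and hence $(1+|u|)(|A|+|S|)$ and $A\cdot Xu$ are locally integrable.

We recall the lemma of Friedrichs. Let $W$ be a smooth first order operator, let $h\in L^s_\loc$ with $1\le s<\infty$, and let a subscript $\eps$ denote Euclidean mollification. Then $Wh_\eps-(Wh)_\eps\to0$ in $L^s_\loc$. With $s=1$ this gives the chain rule $X\Phi(u)=\Phi'(u)Xu$ for $\Phi\in C^1$ with bounded derivative, which we used above.

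\begin{lemma}
Let $u$ have the integrability required in Definition~\ref{def:sol}, and suppose also that $Xu,A\in L^2_\loc$. If $Pu\le0$ in distributions, then $u$ is a subsolution. The same holds for supersolutions.
\end{lemma}

\begin{proof}
By the lemma of Friedrichs, $Xu_\eps\to Xu$ in $L^2_\loc$, and
\[
X_0u_\eps+X^*A_\eps\le S_\eps+R_\eps\qquad\text{with }R_\eps\to0\text{ in }L^2_\loc .
\]
Suppose first that $\Phi'$ is bounded, and multiply by $\Phi'(u_\eps)\ge0$. This gives \eqref{eq:sol} for $u_\eps$, $A_\eps$ and $S_\eps+R_\eps$. Since $A_\eps\cdot Xu_\eps\to A\cdot Xu$ and $S_\eps\to S$ in $L^1_\loc$, we can pass to the limit along a subsequence for which $u_\eps\to u$ almost everywhere. For general $\Phi$, use $\Phi_n'=n\arctan(\Phi'/n)$ and dominated convergence.
\end{proof}

The function class of \cite{DH} consists of the $u$ with $u,Xu\in L^2$ and $X_0u=X^*F+G$ for some $F,G\in L^2$. For such $u$, Lemma~\ref{lem:sobolev} applied to $\eta u$ gives $u\in L^s_\loc$ for all $s<2Q/(Q-2)$. This includes $s=s_0$, so the integrability of $u$ in Definition~\ref{def:sol} is no restriction in that class.

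\begin{remark}[Estimates up to a final time]\label{rem:top}
Suppose that a coordinate $t$ satisfies $X_0t=1$ and $Xt=0$, and that $u$ is given only for $t<t_0$. Apply Lemma~\ref{lem:reduce} and fix $t_1<t_0$. For $t>t_1$ take $a=\mathrm{id}$ and no lower order terms. Then a subsolution $u\ge k$ can be continued by $k$, and a supersolution $u\le n$ by $n$. To see this, multiply the defining inequality for $\Phi-\Phi(k)$, respectively $\Phi-\Phi(n)$, by a decreasing cutoff in $t$. The derivative of the cutoff contributes a term of the right sign.

An unbounded supersolution is first replaced by $u/(1+u/n)$. By the computation in Lemma~\ref{lem:reduce}, this is a supersolution with $\sigma$ multiplied by at most a constant. Letting $n\to\infty$ and $t_1\to t_0$ gives the supremum bound and the weak Harnack inequality on the parts of the balls where $t<t_0$.
\end{remark}

\begin{thebibliography}{99}\small

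\bibitem{ADGLMR} F.~Anceschi, H.~Dietert, J.~Guerand, A.~Loher, C.~Mouhot and A.~Rebucci, \emph{Poincar\'e inequality and quantitative De Giorgi method for hypoelliptic operators}, arXiv:2401.12194.

\bibitem{AEP} F.~Anceschi, M.~Eleuteri and S.~Polidoro, \emph{A geometric statement of the Harnack inequality for a degenerate Kolmogorov equation with rough coefficients}, arXiv:1801.03847.

\bibitem{AAKT} S.~Armstrong, B.~Avelin, T.~Kuusi and A.~Turpeinen, \emph{Coarse ellipticity and De Giorgi--Nash--Moser theory in the optimal range}, arXiv:2610.11879.

\bibitem{BS} P.~Bella and M.~Sch\"affner, \emph{Local boundedness and Harnack inequality for solutions of linear nonuniformly elliptic equations}, Comm. Pure Appl. Math. 74 (2021).

\bibitem{BG} E.~Bombieri and E.~Giusti, \emph{Harnack's inequality for elliptic differential equations on minimal surfaces}, Invent. Math. 15 (1972).

\bibitem{Bony} J.-M.~Bony, \emph{Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es}, Ann. Inst. Fourier 19 (1969).

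\bibitem{CCR} L.~Capogna, G.~Citti and G.~Rea, \emph{A subelliptic analogue of Aronson--Serrin's Harnack inequality}, Math. Ann. 357 (2013).

\bibitem{CMS} G.~Citti, M.~Manfredini and Y.~Sire, \emph{H\"older regularity for weak solutions of H\"ormander type operators}, arXiv:2212.12946.

\bibitem{DeGiorgi} E.~De Giorgi, \emph{Sulla differenziabilit\`a e l'analiticit\`a delle estremali degli integrali multipli regolari}, Mem. Accad. Sci. Torino 3 (1957).

\bibitem{DH} H.~Dietert and J.~Hirsch, \emph{Regularity for rough hypoelliptic equations}, arXiv preprint, September 2022.

\bibitem{DMNZ} H.~Dietert, C.~Mouhot, L.~Niebel and R.~Zacher, \emph{Critical trajectories in kinetic geometry}, arXiv:2508.14868.

\bibitem{Giusti} E.~Giusti, \emph{Direct methods in the calculus of variations}, World Scientific, 2003.

\bibitem{GIMV} F.~Golse, C.~Imbert, C.~Mouhot and A.~Vasseur, \emph{Harnack inequality for kinetic Fokker--Planck equations with rough coefficients and application to the Landau equation}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 19 (2019).

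\bibitem{GI} J.~Guerand and C.~Imbert, \emph{Log-transform and the weak Harnack inequality for kinetic Fokker--Planck equations}, J. Inst. Math. Jussieu 22 (2023).

\bibitem{GM} J.~Guerand and C.~Mouhot, \emph{Quantitative De Giorgi methods in kinetic theory}, J. \'Ec. polytech. Math. 9 (2022).

\bibitem{HK} P.~Haj{\l}asz and P.~Koskela, \emph{Sobolev met Poincar\'e}, Mem. Amer. Math. Soc. 145 (2000).

\bibitem{Hormander} L.~H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math. 119 (1967).

\bibitem{KP} A.~E.~Kogoj and S.~Polidoro, \emph{Harnack inequality for hypoelliptic second order partial differential operators}, arXiv:1509.05245.

\bibitem{Krener} A.~J.~Krener, \emph{A generalization of Chow's theorem and the bang-bang theorem to nonlinear control problems}, SIAM J. Control 12 (1974).

\bibitem{Moser} J.~Moser, \emph{On a pointwise estimate for parabolic differential equations}, Comm. Pure Appl. Math. 24 (1971).

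\bibitem{NSW} A.~Nagel, E.~M.~Stein and S.~Wainger, \emph{Balls and metrics defined by vector fields I: Basic properties}, Acta Math. 155 (1985).

\bibitem{Nash} J.~Nash, \emph{Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math. 80 (1958).

\bibitem{NZ} L.~Niebel and R.~Zacher, \emph{On a kinetic Poincar\'e inequality and beyond}, arXiv:2212.03199.

\bibitem{Nystrom} K.~Nystr\"om, \emph{Weighted Kolmogorov equations: transfer estimates, local boundedness, and Harnack inequalities}, arXiv:2609.21737.

\bibitem{SS} B.~Stovall and B.~Street, \emph{Coordinates adapted to vector fields: canonical coordinates}, Geom. Funct. Anal. 28 (2018); arXiv:1709.04528.

\bibitem{Street} B.~Street, \emph{Multi-parameter Carnot--Carath\'eodory balls and the theorem of Frobenius}, Rev. Mat. Iberoam. 27 (2011); arXiv:0901.2910.

\bibitem{Trudinger} N.~S.~Trudinger, \emph{On the regularity of generalized solutions of linear, non-uniformly elliptic equations}, Arch. Rational Mech. Anal. 42 (1971).

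\bibitem{WZ} W.~Wang and L.~Zhang, \emph{The $C^\alpha$ regularity of a class of non-homogeneous ultraparabolic equations}, Sci. China Ser. A 52 (2009).

\end{thebibliography}

\end{document}
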